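# The Langlands parameter of a simple supercuspidal representation: all split simple groups and all residue characteristics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gross and Reeder predicted that a simple supercuspidal representation has a simple wild Langlands parameter. We prove this for the Fargues–Scholze correspondence, for every split simple group over every $p$-adic field. We identify the parameter, in every representation of the dual group, with the monodromy at infinity of a Kloosterman sheaf. For simply connected groups we also compute its centralizer and prove the formal degree formula. The main tool is an effective comparison between local shtukas in mixed and equal characteristic.

## 1. Introduction

Let $G$ be a split, simply connected, almost simple group over $\mathbb Z$. Write $r$ for its rank, $h$ for its Coxeter number, $Z$ for its centre, and $T\subset B$ for a split maximal torus and a Borel subgroup. The dual group $\hat G$ is adjoint, with Lie algebra $\hat{\mathfrak g}$.

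Let $F/\mathbb Q_p$ be finite, with integers $O$, uniformizer $\varpi$, residue field $k=\mathbb F_q$ and ramification index $e$. Put $F'=k((u))$. We write $W_F\supset I_F\supset I_F^{s}$ for the Weil, inertia and upper ramification groups. We write $\varphi_\pi:W_F\to\hat G(\mathbb C)$ for the Fargues–Scholze parameter [FS] of an irreducible representation $\pi$.

Let $x$ be the point of the apartment where all simple affine roots equal $1/h$. Then $G(F)_{x,1/h}/G(F)_{x,1/h+}$ is a sum of $r+1$ root lines over $k$. Call a character of it *generic* if it is nontrivial on each line. A *simple supercuspidal* representation [GR] is
$$\pi=\text{c-Ind}_J^{G(F)}\chi,\qquad J=Z(k)\times G(F)_{x,1/h},$$
where $\chi$ is generic on the second factor. Replacing $\varpi$ by $u$, the same $\chi$ defines a simple supercuspidal representation $\pi'$ of $G(F')$.

A parameter is *simple wild* if inertia has no nonzero invariants in $\hat{\mathfrak g}$ and the Swan conductor of $\hat{\mathfrak g}$ is $r$.

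The field of norms of $F(\varpi^{1/p^\infty})$ is $F'$, which gives an embedding $\iota:W_{F'}\to W_F$. The first ramification break of this tower is $pe/(p-1)$. So by [Wi], $\iota$ induces filtered isomorphisms
$$\mathrm{Gal}_{F'}/I_{F'}^{s+}\cong \mathrm{Gal}_F/I_F^{s+}\qquad(0\le s<pe/(p-1)).\tag{1}$$

### Previous results

* For classical groups, Arthur's parameter of $\pi$ was determined by Adrian, Kaplan, Oi and Henniart; see [AK], [Oi], [AHKO] and their references. Mieda [Mi] studied the formal degree. Comparisons with [FS] for several classical groups are in [DvHKZ].
* In characteristic $p$, the parameter is simple wild by Heinloth–Ngô–Yun [HNY], Xu–Zhu [XZ] and Li-Huerta [LH1].
* For general $p$-adic groups, Cotner and Feng [CF] compute $\varphi_\pi$ on inertia for representations arising from Yu's construction. In the non-singular case they compute it on a subgroup of finite index. Simple supercuspidals do not arise from that construction when $p\mid h$.
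* Li-Huerta [LH2] compares $F$ with $F'$ on wild inertia when $e$ is sufficiently large.

To our knowledge, even the irreducibility of $\varphi_\pi$ was open for groups such as $F_4(\mathbb Q_3)$, $E_7(\mathbb Q_2)$ and $E_8(\mathbb Q_5)$.

### New results

**Theorem A.** *Let $\pi$ be a simple supercuspidal representation of $G(F)$, with no restriction on $p$ or $F$.*

1. *The parameter $\varphi_\pi$ is simple wild. In particular it is irreducible and has finite image.*
2. *It is trivial on $I_F^{1/2+}$, and $V\circ\varphi_\pi\circ\iota\cong V\circ\varphi_{\pi'}$ for every representation $V$ of $\hat G$. Thus, through (1), $V\circ\varphi_\pi$ is the monodromy at $\infty$ of a Kloosterman sheaf.*
3. *The centralizer $S$ of $\varphi_\pi$ is abelian of order $|Z(k)|$. The $G_{\rm ad}(F)$-orbit of $\pi$ has $|S|$ elements, and the sum of their characters is stable on the elliptic set.*
4. *The formula conjectured by Hiraga–Ichino–Ikeda [HII] holds: $\deg\pi=|\gamma(0,\mathrm{Ad}\circ\varphi_\pi,\psi)|/|S|$.*

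Part 1 extends to all isogeny types, since the correspondence is compatible with central isogenies [FS, IX.6.1]. We do not claim that the isomorphisms in part 2 come from a single element of $\hat G$. Nor do we claim that the orbit in part 3 is the whole fibre of the correspondence.

Theorem A rests on a general comparison, with an explicit bound and no tameness hypothesis.

**Theorem B.** *Let $n\le e$, so that $O/\varpi^n=k[u]/u^n$. Let $\rho$ be a finite-dimensional representation of $G(O/\varpi^n)$. Suppose that*
$$\Pi=\text{c-Ind}_{G(O)}^{G(F)}\rho\qquad\text{and}\qquad \Pi'=\text{c-Ind}_{G(k[[u]])}^{G(F')}\rho$$
*are admissible, and hence finite sums of irreducible supercuspidals. Let $\pi$ be an irreducible summand of $\Pi$.*

1. *For each $\gamma\in I_{F'}$ there is an irreducible summand $\pi'$ of $\Pi'$ such that $\varphi_\pi(\iota\gamma)$ is conjugate to $\varphi_{\pi'}(\gamma)$.*
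2. *Let $0\le s\le e-1$. If the parameters of all irreducible summands of $\Pi'$ are trivial on $I_{F'}^{s+}$, then $\varphi_\pi$ is trivial on $I_F^{s+}$.*

### Method

We express the cohomology of local shtukas through nearby cycles on a scheme of finite type that depends only on $O/\varpi^n$. A second leg lets us recover the parameter from Euler characteristics.

Several ideas are borrowed. Truncated shtukas come from Genestier–Lafforgue [GL]. Comparing formal neighbourhoods through torsors follows Gleason [Gl]. The use of [HKW] to detect stability follows Fu [Fu]. Base change of large prime degree, combined with independence of $\ell$, follows [CF].

## 2. Hecke operators

Fix a prime $\ell\nmid p|G(k)|$ and identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$. Parameters are independent of the prime $\ell\neq p$ and of this identification [Sc, Theorem 1.1]. They have finite image on inertia, and are unchanged when $\pi$ is conjugated by $G_{\rm ad}(F)$ [FS, IX.6.1].

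The following applies to both $F$ and $F'$. Let $j$ be the inclusion of the stratum of trivial bundles in $\mathrm{Bun}_G$. For a finite sum $\Pi$ of irreducible supercuspidals, put
$$H_\Pi(V_1,V_2)=R\mathrm{Hom}(j_!\Pi,\ T_{V_1\boxtimes V_2}\,j_!\Pi),\qquad H_\Pi(V)=H_\Pi(V,1).$$
Hecke operators preserve compact objects, and $\Pi$ is projective and admissible. So this complex is finite-dimensional, with a continuous action of $W_F^2$ [FS, IX.2–3]. We regard it as a virtual representation, so dimensions and traces are alternating sums.

We also use the spectral action [FS, X.1]. Perfect complexes on the stack of parameters act on $D(\mathrm{Bun}_G)$. The operator $T_V$, with its Weil group action, is the action of the tautological bundle attached to $V$. An open and closed substack containing $\varphi_\pi$ cuts out a direct factor containing $j_!\pi$.

Let $\mathfrak c=\hat G/\!/\hat G$, so that $\mathcal O(\mathfrak c)$ is spanned by characters. For $p$-adic $F$, let $\Theta_\Pi$ be the character of $\Pi$ on strongly regular elliptic elements. Let $\Theta_\Pi^{\rm st}$ be its average over stable classes. We use the elliptic inner product, for which irreducible supercuspidal characters are orthonormal.

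**Lemma 2.1.** *Let $F$ be $p$-adic and $\Pi\ne0$. The linear form $V\mapsto\dim H_\Pi(V)$ on $\mathcal O(\mathfrak c)$ is a finite combination of evaluations at points. The coefficient of evaluation at $1$ is $\|\Theta_\Pi^{\rm st}\|^2$, and it is nonzero.*

*Proof.* Let $T'$ be an elliptic maximal torus. Since $H^1(F,G)=1$, the conjugacy classes in a strongly regular stable class of $T'(F)$ form a torsor under the finite group $H^1(F,T')=X_*(T')_{\rm Gal}$.

Apply [HKW, Theorem 6.5.2] with $b=1$. It says that, up to replacing $V$ by its dual, the Hecke operator acts on elliptic characters as
$$\sum_{\lambda\in X_*(T')}\dim V[\lambda]\cdot(\text{translation by }\lambda).$$
By orthogonality, $\dim H_\Pi(V)$ is the inner product of $\Theta_\Pi$ with its image under this operator.

A character $\kappa$ of $H^1(F,T')$ is an element of $\hat T'\subset\hat G$. On its eigenspace the operator is the scalar $\mathrm{tr}(\kappa|V)$. Only finitely many classes $\kappa$ occur, and $\kappa=1$ gives the stable functions. This proves everything except the nonvanishing.

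Let $Y$ be a regular elliptic element of the Lie algebra. By the local character expansion [HC], $\Theta_\Pi^{\rm st}(\exp(p^{2i}Y))$ is a polynomial in $p^i$ for large $i$. Its constant term is a nonzero constant times the sum of the formal degrees of the summands of $\Pi$. So $\Theta^{\rm st}_\Pi\neq0$. ∎

## 3. Comparison of local shtukas

Let $L=k((t))$, with valuation $v$ and completed algebraic closure $C$. A nonzero $t_i\in tk[[t]]$ gives an embedding $F'\to L$, $u\mapsto t_i$. It induces maps $\iota_i':W_L\to W_{F'}$ and $\iota_i=\iota\circ\iota_i'$. These are the maps of Weil groups attached to the legs $u-t_i$ and $\varpi-[t_i]$.

**Proposition 3.1.** *In the setting of Theorem B, suppose $v(t_1)<v(t_2)<q\,v(t_1)$. Then, as virtual representations of $W_L$,*
$$H_\Pi(V_1,V_2)\circ(\iota_1,\iota_2)=H_{\Pi'}(V_1,V_2)\circ(\iota'_1,\iota'_2).$$

During the proof, $F$ denotes either field. We find a formula that depends only on $O/\varpi^n=k[u]/u^n$.

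Put $K=G(O)$, with congruence subgroups $K_N$. Write $\mathbb W(R)=W_O(R)$, with Frobenius $\sigma$, and put $\xi_i=\varpi-[t_i]$.

Our test objects are the products of points $\mathrm{Spa}(R,R^+)$ over $C$. Thus $R^+$ is a product of valuation rings with algebraically closed fraction fields. These form a basis for the v-topology, and functors defined on them are understood to be sheafified. Put $\bar R=R^+/R^{\circ\circ}$. The connected components of $\mathrm{Spec}\,\bar R$ are spectra of valuation rings with algebraically closed fraction fields. Hence $\bar R$-points lift along étale covers, and along perfectly finitely presented proper surjections.

### 3.1. Reduction to galleries

Let $\mathrm{Sht}$ classify modifications from the trivial $G$-bundle to itself at $\xi_1$ and $\xi_2$. A point is a $\sigma$-invariant meromorphic $G$-valued function $f$ on $\mathrm{Spa}\,\mathbb W(R^+)\setminus\{\varpi[t]=0\}$, with poles only along the $\sigma$-translates of the $\xi_i$.

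The group $G(F)$ acts on both sides. The rule $f\mapsto f^{-1}L^+G$ maps $\mathrm{Sht}$ to the product $\mathrm{Gr}_1\times\mathrm{Gr}_2$ of the affine Grassmannians at the two legs. By [FS, IX.3.2], the dual of $H_\Pi(V_1,V_2)$ is
$$\big(H^*(\mathrm{Sht}/K,\ (\mathcal S_1\boxtimes\mathcal S_2)\otimes\mathcal L)\otimes\rho\big)^K.$$
Here the quotient is on the right and the invariants are on the left. The local system $\mathcal L$ is attached to $\rho^\vee$, and $\mathcal S_i$ is the Satake sheaf of $V_i$ or of its dual, according to convention.

Cohomology is computed using lattices modulo powers of $\ell$. Taking $K$-invariants is exact, by our choice of $\ell$. The group $W_L$ acts through $C$. The $\bar k$-linear action used in [FS] differs from this by absolute Frobenius, which is trivial on cohomology.

Let $\mathcal B$ and $\mathcal P_s$ be the smooth affine Bruhat–Tits group schemes over $\mathbb Z_p[z]$ attached to the fundamental alcove and its walls $s$ [PZ, §4]. They equal $G$ after inverting $z$. Under $z\mapsto\varpi$ they give the Iwahori and the minimal parahoric groups. If $\mathcal P$ is $G$ or $\mathcal P_s$, its fibre at $z=0$ acts transitively on a flag variety, namely $G/B$ or $\mathbb P^1$. The group $\mathcal B$ is the dilatation of $\mathcal P$ along the stabilizer of the base point.

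For a word $\mathbf s=(s_1,\dots,s_a)$, consider the space of galleries at a leg:
$$\mathrm{BS}_{\mathbf s}=L^+G\times^{L^+\mathcal B}L^+\mathcal P_{s_1}\times^{L^+\mathcal B}\cdots\times^{L^+\mathcal B} L^+\mathcal P_{s_a}/L^+\mathcal B\longrightarrow\mathrm{Gr}.$$
The direct image of the constant sheaf is equivariant and universally locally acyclic. So it has a class in the Grothendieck group of the Satake category. That class is determined by the compactly supported cohomology of the preimages of the semi-infinite orbits [FS, Chapter VI].

Stratify $\mathrm{BS}_{\mathbf s}$ by the semi-infinite orbit of each chamber. The strata are iterated affine space bundles, whose number and dimensions are determined by the affine Weyl group. So the class lies in $R(\hat G)[\mathbb L^{\pm1}]$, where $\mathbb L$ is the Tate twist, and it is independent of $F$.

If $\mathbf s$ is a reduced word for a dominant translation $\mu$, the image of $\mathrm{BS}_{\mathbf s}$ is $\mathrm{Gr}_{\le\mu}$. The class is then a nonzero multiple of $[V_\mu]$ plus lower terms. A nonzero polynomial in $\mathbb L$ is not a zero divisor on virtual representations of $W_L$.

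By induction on highest weights, it therefore suffices to prove the following. For any two words, put
$$\mathcal M=\big(\mathrm{Sht}\times_{\mathrm{Gr}_1\times\mathrm{Gr}_2}(\mathrm{BS}_{\mathbf s_1}\times\mathrm{BS}_{\mathbf s_2})\big)/K.$$
Then the virtual representation $(H^*(\mathcal M,\mathcal L)\otimes\rho)^K$ is the same for both fields.

### 3.2. Integral coordinates

Let $\mathcal P_0,\dots,\mathcal P_m$ be the sequence
$$G,\quad(\mathcal P_s)_{s\in\mathbf s_1},\quad G,\quad(\mathcal P_s)_{s\in\mathbf s_2},\quad G.$$
Place a copy $\mathcal B_j$ of $\mathcal B$ between $\mathcal P_{j-1}$ and $\mathcal P_j$. Set $z=\xi_1$ to the left of the middle $G$, and $z=\xi_2$ to its right. For a perfect $k[[t]]$-algebra $R$, put
$$\Omega(R)=\prod_{j=0}^m\mathcal P_j(\mathbb W(R)),\qquad \mathcal H(R)=G(\mathbb W(R))\times\prod_{j=1}^m\mathcal B_j(\mathbb W(R)).$$
For $\mathbf p\in\Omega(R)$, let $A(\mathbf p)=p_0\cdots p_m\in G(\mathbb W(R)[1/\xi_1\xi_2])$. The group $\mathcal H$ acts by
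$$(g,b)\mathbf p=(gp_0b_1^{-1},\ b_1p_1b_2^{-1},\ \dots,\ b_mp_m\sigma(g)^{-1}).$$

On perfect $k$-algebras, where $t=0$, define
$$\tilde X(R)=\{(\mathbf p,y)\in\Omega(R)\times G(\mathbb W(R)[1/\varpi]):\ A(\mathbf p)=y^{-1}\sigma(y)\}.$$
Let $(g,b)$ send $y$ to $yg^{-1}$, and put $X=\tilde X/\mathcal H$. This classifies galleries from a vertex to its Frobenius translate. It is an increasing union of perfect projective schemes $X_i$, obtained by bounding $y$ by Schubert varieties [BS]. The group $G(F)$ acts by left multiplication on $y$, and $K$ preserves each $X_i$.

**Lemma 3.2.** *The space $\mathcal M$ is the quotient of*
$$\{(\mathbf p,y):\ \mathbf p\in\Omega(R^+),\ (\bar{\mathbf p},y)\in\tilde X(\bar R)\}$$
*by a free action of $\mathcal H(R^+)$, compatibly with $G(F)\times W_L$. The $K/K_n$-torsor defining $\mathcal L$ is the torsor of solutions of $f_-\sigma(f_-)^{-1}=A(\mathbf p)$ in $G(\mathbb W(R)/\varpi^n)$.*

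*Proof.* Choose $\epsilon\in\mathbb Z[1/p]$ with $v(t_2)/q<\epsilon<v(t_1)$. Cover the analytic locus of $\mathrm{Spa}\,\mathbb W(R^+)$ by
$$D_-=\{|\varpi|\le|[t^\epsilon]|\ne0\},\qquad D_+=\{|[t^\epsilon]|\le|\varpi|\ne0\}.$$
Both legs lie strictly inside the fundamental annulus $|[t^{q\epsilon}]|\le|\varpi|\le|[t^\epsilon]|$. We use two known facts.

* We have $\mathcal O(D_+\cup D_-)=\mathbb W(R^+)$. Every $G$-bundle on $D_+\cup D_-$ extends to $\mathrm{Spec}\,\mathbb W(R^+)$ and is therefore trivial. This is due to Kedlaya, Anschütz and Gleason; see [Gl], and [LH1, §3] in characteristic $p$.
* If $A$ is regular near $\varpi=0$, the solutions of $f_-\sigma(f_-)^{-1}=A$ in $G(\mathbb W(R))$ converge near $\varpi=0$ and form a $K$-torsor. See [KL, Theorem 8.5.3] and [LH1, §3].

*From $(\mathbf p,y)$ to a point of $\mathcal M$.* Put $A=A(\mathbf p)$. We claim that there is a unique $f_+\in G(\mathcal O(D_+))$ that reduces to $y$ and satisfies $f_+^{-1}\sigma(f_+)=A$.

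Bott–Samelson maps are proper and surjective, so $y$ is a product of elements of standard parahoric groups. By Hensel's lemma it lifts to $\tilde y\in G(\mathbb W(R^+)[1/\varpi])$. In a faithful representation,
$$A':=\tilde yA\sigma(\tilde y)^{-1}=1+(\varpi\xi_1\xi_2)^{-c}M,$$
where $M$ has entries in $\mathbb W(R^{\circ\circ})$.

For small $\delta>0$, the element $t^\delta$ divides $t_1$, $t_2$ and the first $3c$ Teichmüller coefficients of these entries. Hence $A'$ is integral modulo $[t^\delta]$. Lift its reduction to $A_0\in G(\mathbb W(R^+))$. Then $A_0\equiv1$ modulo $\mathbb W(R^{\circ\circ})$, so $g=A_0\sigma(A_0)\sigma^2(A_0)\cdots$ converges.

After replacing $\tilde y$ by $g^{-1}\tilde y$, we have $A'\equiv1$ modulo $[t^\delta]$. Now $w=A'\sigma(A')\sigma^2(A')\cdots$ converges on $D_+$, and $f_+=w^{-1}\tilde y$ works. Two solutions differ by a $\sigma$-invariant element, that is, by a continuous $G(F)$-valued function on $\mathrm{Spa}(R,R^+)$. Such a function is determined by its reduction. This proves the claim.

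Choose $f_-$ using the second fact. Its functional equation extends it to $D_-$. Both $f_+$ and $f_-$ continue meromorphically, and $f=f_+f_-$ is a point of $\mathrm{Sht}$, well defined modulo $K$. On the fundamental annulus,
$$A=f_-\,f^{-1}\,\sigma(f_+),\tag{2}$$
and the outer factors are regular. The chambers $f_-^{-1}p_0\cdots p_{j-1}L^+\mathcal B_j$ give the two required galleries.

*From a point of $\mathcal M$ to $(\mathbf p,y)$.* By the first fact, $f=f_+f_-$ on $D_+\cap D_-$, with $f_\pm$ regular on $D_\pm$. This factorization is unique up to $G(\mathbb W(R^+))$. Let $y$ be the reduction of $f_+$. By (2), the function $A=f_+^{-1}\sigma(f_+)=f_-\sigma(f_-)^{-1}$ lies in $G(\mathbb W(R^+)[1/\xi_1\xi_2])$.

Translate the galleries by $f_-$ and construct $p_0,\dots,p_{m-1}$ successively. At each step the next chamber is a point of a flag variety over the untilt $R^\sharp$ at the relevant leg. It extends uniquely to $R^{\sharp+}=\mathbb W(R^+)/\xi_i$, which is a product of valuation rings. By smoothness it is represented by some $p_j\in\mathcal P_j(\mathbb W(R^+))$, unique modulo $\mathcal B_{j+1}(\mathbb W(R^+))$.

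Finally, $p_m=(p_0\cdots p_{m-1})^{-1}A$ has no poles, so it is integral. The choices made form a torsor under $\mathcal H(R^+)$, and the two constructions are mutually inverse. ∎

### 3.3. Nearby cycles

Let $\Omega_n$ be the smooth affine $k[[t]]$-scheme
$$R\mapsto\prod_j\mathcal P_j(R[u]/u^n),\qquad z=u-t_i.$$
On its generic fibre, $A$ takes values in $G(R[u]/u^n)$. The Lang torsor and $\rho^\vee$ then define a local system $\mathcal L_n$. Let $\Psi$ be its nearby cycles complex on $\Omega_{n,\bar k}$, with its $W_L$-action. **The scheme $\Omega_n$ and the complex $\Psi$ are the same for both fields.**

Given a map $U\to X$, let $\mathcal M_U$ classify points of $\mathcal M$ together with a lift to $U(\bar R)$ of their image in $X(\bar R)$.

**Lemma 3.3.** *Let $U$ be the perfection of an affine scheme of finite type over $\bar k$, and let $(\bar{\mathbf p},y)\in\tilde X(U)$. There is an isomorphism*
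$$R\Gamma(\mathcal M_U,\mathcal L)\cong R\Gamma(U,\bar{\mathbf p}^*\Psi).$$
*It is functorial in $(U,\bar{\mathbf p},y)$ and compatible with the action of $G(F)\times W_L$ on such triples. If $U$ is a point, it is unchanged when the lift is changed by an element of $\mathcal H(\bar k)$ that is trivial modulo $\varpi^n$.*

*Proof.* Let $\mathcal T$ classify pairs in $U(\bar R)\times\Omega(R^+)$ with the same image in $\Omega(\bar R)$. Define $\mathcal T_n$ in the same way using $\Omega_n$. Choose a closed embedding of a finite type model of $U$ in $\mathbb A^N$. Let $]U[$ be the tube of the graph of $\bar{\mathbf p}$ in $\mathbb A^N\times\Omega_n$. We have maps
$$\mathcal M_U\longleftarrow\mathcal T\longrightarrow\mathcal T_n\longleftarrow\ ]U[.$$
By Lemma 3.2, $\mathcal L$ and $\mathcal L_n$ have the same pullback to $\mathcal T$.

By Hensel's lemma, all three maps are torsors. The groups are, in order:

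* the congruence subgroup of $\mathcal H(R^+)$ for the ideal $\mathbb W(R^{\circ\circ})$;
* the congruence subgroup of $\Omega(R^+)$ for the ideal $\varpi^n\mathbb W(R^{\circ\circ})$;
* the additive group $(R^{\circ\circ})^N$.

Étale coordinates at the identity, followed by Teichmüller expansion, identify each of these sheaves with a countable product of open unit discs. Such a product is a filtered union of products of closed discs. Each of those is an inverse limit of finite-dimensional closed polydiscs. So it is universally acyclic for $\ell$-power torsion coefficients, and all three maps induce isomorphisms on cohomology.

Berkovich's theorem [Be, Theorem 3.1] identifies the cohomology of a tube with the cohomology of the restricted nearby cycles. With smooth base change for $\mathbb A^N\times\Omega_n\to\Omega_n$, it gives $R\Gamma(]U[,\mathcal L_n)=R\Gamma(U,\bar{\mathbf p}^*\Psi)$.

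The resulting isomorphism is induced by the natural base change map $R\Gamma(U,\bar{\mathbf p}^*\Psi)\to R\Gamma(\mathcal T_n,\mathcal L_n)$. So it is functorial and independent of the embedding. For the last assertion, lift the given element to an element of $\mathcal H(O_C)$ that is trivial modulo $\varpi^n$. This lift identifies the two spaces $\mathcal T$ over both $\mathcal M_U$ and $\mathcal T_n$. ∎

The rule $U\mapsto R\Gamma(\mathcal M_U,\mathcal L)$ satisfies étale descent. So it defines a complex $\Phi$ on each $X_{i,\bar k}$. Lifts to $\tilde X$ exist étale locally. By Lemma 3.3, $\Phi$ is constructible and compatible with restriction between the $X_i$, and its stalk at $[\mathbf p,y]$ is $\Psi_{\mathbf p}$. Since $\mathcal M=\bigcup\mathcal M_{X_i}$, with finite coefficients we have
$$H^*(\mathcal M,\mathcal L)=\varprojlim_iH^*(X_{i,\bar k},\Phi).$$

**Lemma 3.4.** *For large $i$, we have $(H^*(\mathcal M,\mathcal L)\otimes\rho)^K=(H^*(X_{i,\bar k},\Phi)\otimes\rho)^K$.*

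*Proof.* On $X$ the element $y^{-1}\sigma(y)$ is bounded. The Rapoport–Zink finiteness theorem (see [HV] for both characteristics) gives a bounded set $\Sigma\subset G(\breve F)$ such that every $y$ lies in $g\Sigma$ for some $g\in G(F)$.

There is therefore an $N$, independent of the point $[\mathbf p,y]$, with the following property. For $\kappa\in gK_Ng^{-1}$, the conjugates of $\kappa$ by $y$ and by the elements $yp_0\cdots p_{j-1}$ form an element of $\mathcal H(\bar k)$ that is trivial modulo $\varpi^n$. This element carries $(\mathbf p,\kappa y)$ to $(\mathbf p,y)$. By Lemma 3.3, $gK_Ng^{-1}$ fixes the point and acts trivially on its stalk.

Since $\Pi^{K_N}$ is finite-dimensional, Mackey's formula gives $\rho^{K\cap gK_Ng^{-1}}=0$ outside finitely many double cosets $KgK_N$. So there is an $i_0$ such that, at every point $\zeta\notin X_{i_0}$, the stabilizer of $\zeta$ in $K$ has no invariants in $H^*(\Phi_\zeta)\otimes\rho$. The same $i_0$ works modulo every power of $\ell$.

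The group $K$ acts on $X_i$, and on the cohomology sheaves of $\Phi$, through a finite quotient. Pushing forward to the quotient scheme gives $(H_c^*(X_i\setminus X_{i_0},\Phi)\otimes\rho)^K=0$. The lemma follows by excision. ∎

### 3.4. The trace

Let $\tau\in W_L$ lift the $d$-th power of geometric Frobenius, with $d\ge1$. Traces of such elements determine a virtual representation. Use the subscript $d$ for the unramified extension of degree $d$. For $\mathbf p\in\Omega(k_d)$, put
$$\psi_\tau(\mathbf p)=\mathrm{tr}(\tau\,|\,\Psi_{\mathbf p}).$$
This function is $\mathcal H(k_d)$-invariant, factors through $\Omega_n(k_d)$, and is the same for both fields.

Apply the Grothendieck–Lefschetz formula to the twists of $X_i$ by $\kappa\in K$. The trace of $\tau$ on the space in Lemma 3.4 becomes an average over $\kappa$, weighted by the character of $\rho$. The quantity averaged is the sum of the stalk traces at the points $\zeta$ with $\sigma^d\zeta=\kappa\zeta$.

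By Lang's theorem, choose $c\in G(\breve O)$ with $\sigma^d(c)=c\kappa^{-1}$. Put $a=c\sigma(c)^{-1}\in G(O_d)$. The substitution $y\mapsto cy$ identifies those points $\zeta$ with the $\mathcal H(k_d)$-orbits of pairs
$$(\mathbf p,y)\in\Omega(k_d)\times G(F_d),\qquad yA(\mathbf p)\sigma(y)^{-1}=a,$$
subject to the bound on $y$ that defines $X_i$. By Lemma 3.3, the stalk trace is $\psi_\tau(\mathbf p)$.

The map $\kappa\mapsto a$ is Shintani's bijection from conjugacy classes to $\sigma$-conjugacy classes, and it preserves the probability measures. It turns the weight into a $\sigma$-class function $\theta$ on $G(O_d/\varpi^n)$, the same for both fields. Inflate $\theta$ to $G(O_d)$ and extend it by zero.

The set $\Omega(k_d)/\prod_j\mathcal B_j(O_d)$ is a union of $c_d$ right $G(O_d)$-cosets, where $c_d$ is the number of galleries over $k_d$. The map $A$ sends each of them bijectively onto a coset in $G(F_d)$. So, with the probability measure on $\Omega(k_d)$, the trace is
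$$c_d\sum_{y\in G(F_d)/G(O_d)}\ \int_{\Omega(k_d)}\psi_\tau(\mathbf p)\,\theta\big(yA(\mathbf p)\sigma(y)^{-1}\big)\,d\mathbf p,\tag{3}$$
where $y$ is subject to the same bound.

The integral depends only on the double coset $G(O_d)yG(O_d)$. The number of cosets in each double coset is independent of the field, and so is $c_d$. We may thus take $y=\dot w$, a reduced product of the standard representatives $\dot s$ of simple affine reflections.

Let $\mathrm{Iw}_n=\ker(\mathcal B(O_d)\to\mathcal B(O_d/\varpi^n))$. Write $\mu_g$ for the uniform probability measure on $\mathrm{Iw}_n\,g\,\mathrm{Iw}_n$. Ganapathy's theorem [Ga, §3] says that the $\mathrm{Iw}_n$-Hecke algebras of our two fields are isomorphic. The isomorphism matches the basis elements $\mu_{b\dot wb'}$, for $b,b'\in\mathcal B(O_d/\varpi^n)$.

Restrict the integral in (3) to one fibre $\prod_j C_j$ of $\Omega(k_d)\to\Omega_n(k_d)$. Let $\nu_j$ be the uniform probability measure on $C_j$. Both $\nu_j$ and $\theta$ are $\mathrm{Iw}_n$-bi-invariant. So the contribution of this fibre is
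$$\frac{\psi_\tau(\mathbf p)}{|\Omega_n(k_d)|}\,\big\langle\theta,\ \mu_{\dot w}*\nu_0*\cdots*\nu_m*\mu_{\dot w^{-1}}\big\rangle.$$
By the Bruhat decomposition of each parahoric group, Ganapathy's isomorphism matches the $\nu_j$, and it matches the values of $\theta$ on basis elements. Hence (3) is the same for both fields. This proves Proposition 3.1. ∎

**Corollary 3.5.** *In the setting of Theorem B:*

1. $H_\Pi(V)\circ\iota=H_{\Pi'}(V)$.
2. *For $\gamma\in I_{F'}$, we have $\mathrm{tr}((\iota\gamma,1)\,|\,H_\Pi(V_1,V_2))=\mathrm{tr}((\gamma,1)\,|\,H_{\Pi'}(V_1,V_2))$.*

*Proof.* By the $\ell$-adic monodromy theorem, some open subgroup of $I_{F'}$ acts unipotently through the second leg on both sides. Choose a finite separable totally ramified extension of $F'$ whose inertia group lies in this subgroup and whose degree is not a power of $p$. Identify this extension with $L$, and let $t_2$ be the image of $u$.

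Take $t_1=t^{q^j}$ with $q^j<v(t_2)<q^{j+1}$. Then $\iota_1'$ is an isomorphism, while $I_L$ acts unipotently through the second leg. A commuting unipotent operator does not change a trace. Proposition 3.1 now gives part 2, and taking $V_2=1$ gives part 1. ∎

## 4. Proof of Theorem B

**Part 1.** Fix $\gamma$. Define a linear form on $\mathcal O(\mathfrak c\times\mathfrak c)$ by
$$m(V_1\otimes V_2)=\mathrm{tr}((\iota\gamma,1)\,|\,H_\Pi(V_1,V_2)).$$
Define $m'$ in the same way for $\Pi'$. By Corollary 3.5, $m=m'$.

Write $\Pi=\bigoplus_g\Pi_g$, grouping the summands by the conjugacy class of $g=\varphi_\pi(\iota\gamma)$. On the stack of parameters over $\overline{\mathbb Q}_\ell$, the semisimple part of the image of $\iota\gamma$ has finite order, and its conjugacy class is locally constant. Where this class is $g$, the tautological torsor reduces to the centralizer $\hat G_g$.

So $\mathrm{Rep}(\hat G_g)$ acts on the corresponding factor of $D(\mathrm{Bun}_G)$. The generalized eigenspaces of $\iota\gamma$ on $T_{V_1}$ are the actions of the eigenspaces of $g$ in $V_1$.

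It follows that $m=\sum m_g$, where $m_g$ is the form attached to $\Pi_g$. Moreover, $m_g(V_1\otimes V_2)$ depends linearly on the class function $s\mapsto\mathrm{tr}(gs|V_1)\,\mathrm{tr}(s|V_2)$ on $\hat G_g$. Thus $m_g$ kills the ideal of
$$Y_g=\{([gs],[s]):s\in\hat G_g\}\subset\mathfrak c\times\mathfrak c.$$
Since $\hat G_g/\!/\hat G_g\to\mathfrak c$ is finite, $Y_g$ is closed and finite over the second factor. Its only point above $1$ is $([g],1)$. The same statements hold for $m'$.

Suppose that a class $g$ occurs for $\Pi$ but not for $\Pi'$. Let $Y$ be the union of the $Y_{g'}$ over all other classes that occur for either. The equality $m=m'$ shows that $m_g$ also kills the ideal of $Y$.

The intersection $Y\cap Y_g$ has no point above $1$. So the sum of the two ideals contains some $1\otimes f$ with $f(1)\ne0$. Then $m_g(1\otimes ff_2)=0$ for all $f_2\in\mathcal O(\mathfrak c)$. This contradicts Lemma 2.1 for $\Pi_g$.

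**Part 2.** Let $M$ be the fixed field of $I_F^{s+}\cap\ker\varphi_\pi$. It is Galois over $F$. Part 1 applies to the uniformizers $(\varpi,u)$ and also to $(\varpi(1+\varpi),u(1+u))$, with the same $\Pi'$. For either choice, $\iota(I_{F'}^{s+})$ therefore acts trivially on $M$.

The extension $F((1+\varpi)^{1/p})/F$ has break $pe/(p-1)-1$. This lies strictly between $s$ and $pe/(p-1)$. By (1), $\iota(I_{F'}^{s+})$ moves $(1+\varpi)^{1/p}$, so this root is not in $M$. Hence one of our two uniformizers, say $\varpi_1$, is not a $p$-th power in $M$.

By the usual criterion, $X^{p^j}-\varpi_1$ is irreducible over $M$ for all $j$. For $p=2$ we must exclude the case $\varpi_1\in-4M^4$. There $M$ would contain a root of the $F$-irreducible polynomial $X^4+\varpi_1/4$. Being Galois, it would contain $\sqrt{-1}$, and hence $\sqrt{\varpi_1}$, which is false.

Use the embedding $\iota$ attached to $\varpi_1$. Then $\mathrm{Gal}_{F'}$ surjects onto $\mathrm{Gal}(M/F)$. So any element of $I_F^{s+}$ acts on $M$ as some $\iota\gamma$. Necessarily $\iota\gamma\in I_F^{s+}$, so $\gamma\in I_{F'}^{s+}$ by (1), and the action is trivial. Thus $I_F^{s+}\subset\ker\varphi_\pi$. ∎

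## 5. Centralizers and packets

We first record the known result in characteristic $p$.

**Theorem 5.1** ([HNY], [XZ], [LH1]). *If $\pi'$ is a simple supercuspidal representation of $G(F')$, then $\varphi_{\pi'}$ is simple wild. For each $V$, the representation $V\circ\varphi_{\pi'}$ is the monodromy at $\infty$ of the associated Kloosterman sheaf.*

Indeed, [HNY] constructs a cusp form on $\mathbb P^1$ with component $\pi'$ at $\infty$, whose Hecke eigenvalues are given by the Kloosterman sheaf. Chebotarev's theorem and local-global compatibility [LH1, Theorem A] identify $V\circ\varphi_{\pi'}$.

The monodromy is simple wild by [HNY, Theorem 2] when $G$ is simply laced or $p$ is good. In the remaining cases $Z(k)=1$. The multiplicative character in the construction may then be taken trivial, and [XZ, §1.2.10 and §4.5] applies.

Say that a parameter with finite inertia image $\Gamma$ has **property $(*)$** if the following hold.

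* We have $\hat{\mathfrak g}^\Gamma=0$, and wild inertia acts nontrivially on $\hat{\mathfrak g}$.
* There is $\gamma_0\in\Gamma$, of order prime to $p$, with $\dim\hat{\mathfrak g}^{\gamma_0}=r$.
* Wild inertia acts trivially on every $\Gamma$-submodule $U\subset\hat{\mathfrak g}$ with $U^{\gamma_0}=0$.

This property depends only on the action of inertia and wild inertia on $\hat{\mathfrak g}$.

**Lemma 5.2.** *A simple wild parameter $\varphi$ over $F'$ has property $(*)$ and is trivial on $I_{F'}^{1/2+}$.*

*Proof.* By the Katz–Gabber theorem [Ka], the $\Gamma$-extension of $\bar k((u))$ extends to a $\Gamma$-cover of $\mathbb G_m$ that is tame at the other puncture. Let $\gamma_0$ generate the inertia group there.

Let $U\subset\hat{\mathfrak g}$ be a submodule. Its middle extension to $\mathbb P^1$ has no $H^0$ or $H^2$. The Grothendieck–Ogg–Shafarevich formula therefore gives $\mathrm{Sw}(U)\ge\dim U^{\gamma_0}$. On the other hand, $\mathrm{Sw}(\hat{\mathfrak g})=r\le\dim\hat{\mathfrak g}^{\gamma_0}$. So equality holds for every $U$, which proves $(*)$.

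Let $s$ be the largest break, and take $g\ne1$ in $\varphi(I_{F'}^s)$. The roots $\alpha$ with $\alpha(g)\ne1$ span the root space, since every root either lies in their span or is orthogonal to it. So there are at least $2r$ of them. Hence $r=\mathrm{Sw}(\hat{\mathfrak g})\ge2rs$. ∎

**Lemma 5.3.** *Let $\varphi$ have property $(*)$, over a local field with residue field $k$. Then its centralizer $S$ is abelian and $|S|\le|Z(k)|$.*

*Proof.* Take commutators of lifts to the simply connected cover of $\hat G$. This gives a bimultiplicative pairing $c$ between $S$ and the image of $\varphi$, with values in $\pi_1(\hat G)$. For $s\in S$, the map $c(s,\cdot)$ is a character of the Weil group. Since $\gamma_0$ has order prime to $p$, class field theory shows that $c(s,\gamma_0)$ is killed by $q-1$. The group $\pi_1(\hat G)[q-1]$ has order $|Z(k)|$. So it suffices to show that $s\mapsto c(s,\gamma_0)$ is injective.

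Suppose $c(s,\gamma_0)=1$. By Steinberg's connectedness theorem, $s$ lies in the maximal torus containing the regular element $\gamma_0$. Hence $U=(\mathrm{Ad}\,s-1)\hat{\mathfrak g}$ has no nonzero $\gamma_0$-fixed vectors, and wild inertia acts trivially on $U$.

The subalgebra generated by $U$ is normalized by $U$ and by $\hat{\mathfrak g}^s$, so it is an ideal. If $s\neq1$, it is all of $\hat{\mathfrak g}$. Wild inertia would then act trivially on $\hat{\mathfrak g}$, contradicting $(*)$. ∎

**Lemma 5.4.** *Let $\pi$ be an irreducible supercuspidal representation whose parameter $\varphi$ has property $(*)$. Let $\Pi$ be a sum of $N\ge|Z(k)|$ distinct conjugates of $\pi$ under the adjoint group.*

1. *Over either field, if $\dim H_\Pi(V)=N\dim V$, then $H_\Pi(V)=N\,[V\circ\varphi]$.*
2. *Over a $p$-adic field, this hypothesis holds for every $V$. Moreover $N=|S|=|Z(k)|$, and $\Theta_\Pi$ is stable.*

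*Proof.* Since inertia has no invariants in $\hat{\mathfrak g}$, the component of $\varphi$ in the stack of parameters is $BS$. The compact objects of the corresponding factor of $D(\mathrm{Bun}_G)$ are sums of shifted supercuspidals on the basic strata [FS, §X.2]. As $G$ is simply connected, the trivial bundle is the only basic stratum.

Each character $\delta$ of $S$ acts on this factor by an autoequivalence $\mathrm{Act}_\delta$, which permutes the simple objects up to shift. Let $V_\delta$ be the $\delta$-eigenspace of $V$, with the Weil group acting through $\varphi$. Then
$$H_\Pi(V)=\sum_\delta a_\delta(\Pi)\,[V_\delta],\qquad a_\delta(\Pi)=\dim R\mathrm{Hom}(j_!\Pi,\mathrm{Act}_\delta\, j_!\Pi)\le N.$$
This proves part 1.

For part 2, compare the coefficients of evaluation at $1$ using Lemma 2.1. We get
$$\|\Theta^{\rm st}_\Pi\|^2=|S|^{-1}\sum_\delta a_\delta(\Pi),$$
and likewise for $\pi$. If $\mathrm{Act}_\delta$ sends $j_!\pi$ to a shift of itself, the shift is zero, because $\delta$ has finite order. Thus $a_\delta(\pi)\in\{0,1\}$, and $\|\Theta_\pi^{\rm st}\|^2\ge1/|S|$.

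Conjugation by $G_{\rm ad}(F)$ preserves stable classes, so $\Theta^{\rm st}_\Pi=N\Theta^{\rm st}_\pi$. With Lemma 5.3, this gives
$$N=\|\Theta_\Pi\|^2\ge\|\Theta_\Pi^{\rm st}\|^2\ge N^2/|S|\ge N^2/|Z(k)|\ge N.$$
So equality holds throughout. In particular $\Theta_\Pi$ is stable and every $a_\delta(\Pi)$ equals $N$. ∎

## 6. Proof of Theorem A

A simple supercuspidal representation has level $n=2$, so Theorem B applies to it directly only when $e\ge2$. To cover all fields at once, we first pass to a tame extension.

### 6.1. Congruent parameters

Call two parameters *congruent modulo $\ell$* if all integral invariant functions on powers of $\hat G$ take congruent $\ell$-adic integer values on them. Congruent homomorphisms from a finite group of order prime to $\ell$ are conjugate [DHKM, Appendix A].

**Lemma 6.1.** *Let $\varphi_1$ have inertia image $\Gamma_1$ with $\hat{\mathfrak g}^{\Gamma_1}=0$. Let $\mathcal N$ be the normalizer of $\Gamma_1$ in $\hat G$, which is finite. If $\ell\nmid p|\mathcal N|$, then every parameter $\varphi_2$ congruent to $\varphi_1$ modulo $\ell$ is conjugate to $\varphi_1$.*

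*Proof.* The kernel $I^{(\ell)}$ of the tame character $I\to\mathbb Z_\ell(1)$ has pro-order prime to $\ell$. So we may assume $\varphi_2=\varphi_1$ on it. It is normal in the Weil group, and $\varphi_1(I^{(\ell)})=\Gamma_1$. Both parameters therefore take values in $\mathcal N$. They factor through a finite group of order prime to $\ell$, so they are conjugate. ∎

Put $\varphi'=\varphi_{\pi'}$ and $\Gamma=\varphi'(I_{F'})$. Up to conjugacy, $\hat G$ has finitely many subgroups of order $|\Gamma|$. Among them, consider those with no nonzero invariants in $\hat{\mathfrak g}$. Choose a prime $a$ larger than $q$, than $h$, and than the orders of their normalizers. Then $a$ is prime to $p$ and to the order of the centre.

Let $b$ be a prime factor of $(q^a-1)/(q-1)$. Then $b\equiv1\pmod a$, so $b>a$. Let $F_1/F$ be unramified of degree $a$, with residue field $k_1$. Put $E=F_1(\varpi^{1/b})$, which is cyclic of degree $b$ over $F_1$. Define $F_1'$ and $E'$ in the same way.

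### 6.2. The lifted representations

We index Moy–Prasad groups using the valuation of $F$. Composing $\chi$ with norm and trace gives a generic character $\chi_1$ of $J_1=Z(k_1)\times G(F_1)_{x,1/h}$. It is Galois invariant and restricts to $\chi^a$ on $J$. Let $\pi_1$ be the resulting simple supercuspidal representation.

Since $b$ is prime to $h$, the point $x$ lies inside an alcove for $G(E)$. For the same reason, the only affine roots over $E$ with value $1/h$ at $x$ are the $r+1$ simple affine roots over $F$. Put $J_E=Z(k_1)\times G(E)_{x,0+}$. Then the finite group
$$Q=J_E/G(E)_{x,1/h+}$$
contains $J_1/G(F_1)_{x,1/h+}$ as a central subgroup of $p$-power index.

The representation of $Q$ induced from $\chi_1^b$ has dimension prime to $b$. So it has a $\mathrm{Gal}(E/F_1)$-invariant irreducible constituent $\lambda$, whose dimension is a power of $p$. Put
$$\pi_E=\text{c-Ind}_{J_E}^{G(E)}\lambda.$$

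Suppose that $g$ intertwines two generic characters of $G(E)_{x,1/h}$. We claim that $g\in G(E)_{x,0}$. By the Bruhat decomposition, we may assume that $g$ normalizes $T$. If $gx\ne x$, one of the $r+1$ affine roots exceeds $1/h$ at $gx$. On its root group, one character is nontrivial and the conjugate of the other is trivial. This proves the claim.

The group $T_{\rm ad}(k_1)$ acts freely on generic characters. So the intertwining set of $\lambda$ is $J_E$. Hence $\pi_E$ is irreducible, and so is its reduction modulo $b$. Moreover, its conjugates under the cokernel of $T(k_1)\to T_{\rm ad}(k_1)$ are $N=|Z(k_1)|$ distinct representations. Let $\Pi_E$ be their sum. The same argument shows that $\pi$ and $\pi_1$ remain irreducible modulo $a$ and $b$, and that $\pi$ has at least $|Z(k)|$ distinct conjugates.

Move $x$ into the fundamental alcove of $G(E)$ by a standard affine Weyl group representative. Then $J_E\subset G(O_E)$. Since $b-1\ge b/h$, the group $G(E)_{x,1/h+}$ contains the $b$-th congruence subgroup of $G(O_E)$. So $Q$ is a subquotient of $G(O_E/\varpi_E^b)$, and $b\le e(E/\mathbb Q_p)$.

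This identifies $Q$ with its counterpart over $E'$, compatibly with the Galois action and the root coordinates. Transporting $\lambda$ gives $\pi_E'$ and $\Pi_E'$. The pair $(\Pi_E,\Pi_E')$ satisfies the hypotheses of Theorem B with $n=b$.

**Lemma 6.2.** *The parameter $\varphi_{\pi_1}$ is congruent to $\varphi_\pi|_{W_{F_1}}$ modulo $a$. The parameter $\varphi_{\pi_E}$ is congruent to $\varphi_{\pi_1}|_{W_E}$ modulo $b$. The same holds over $F'$.*

*Proof.* We use Feng's theorem [Fe, Theorem 1.3.1] for a cyclic extension of prime degree $\ell\ne p$. It concerns a Galois-invariant irreducible $\overline{\mathbb F}_\ell$-representation over the larger field. It says that the parameter of its Frobenius twist is the semisimplified restriction of the parameter of any irreducible subquotient of its Tate cohomology.

Take $\ell=b$, and write bars for reductions. In $\bar\pi_E$, the functions supported on $J_EG(F_1)$ form a direct summand for $G(F_1)\times\mathrm{Gal}(E/F_1)$. This summand is
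$$\big(\text{c-Ind}_{J_1}^{G(F_1)}\bar\chi_1^{\,b}\big)\otimes\bar\lambda,$$
with the Galois group acting on $\bar\lambda$. The Tate cohomology of $\bar\lambda$ is nonzero, since $b\nmid\dim\lambda$. The first factor is the Frobenius twist of $\bar\pi_1$.

Apply Feng's theorem and undo the twist on both sides. Excursion operators commute with reduction, so we obtain the congruence modulo $b$. The proof modulo $a$ is identical, with $\chi_1$ in place of $\lambda$. By [Sc], both congruences concern the same complex parameters. ∎

### 6.3. Conclusion

*The comparison over $E$.* Lemmas 6.1 and 6.2, applied over $F'$, show that $\varphi_{\pi_E'}$ is conjugate to $\varphi'|_{W_{E'}}$. Its inertia image is $\Gamma$, since $b\nmid|\Gamma|$. By Theorem 5.1 and Lemma 5.2, it has property $(*)$ and is trivial on $I_{E'}^{(b/2)+}$.

All summands of $\Pi'_E$ have this parameter, and $b/2\le b-1$. By Theorem B, $\varphi_{\pi_E}$ is trivial on $I_E^{(b/2)+}$, and the two adjoint representations of inertia correspond under (1). So $\varphi_{\pi_E}$ has property $(*)$, and its inertia image $\Gamma_1$ has order $|\Gamma|$.

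Lemma 5.4 gives $H_{\Pi_E}(V)=N[V\circ\varphi_{\pi_E}]$. By Corollary 3.5, $H_{\Pi_E'}(V)$ has dimension $N\dim V$. So Lemma 5.4(1) applies over $E'$, and Corollary 3.5 yields
$$V\circ\varphi_{\pi_E}\circ\iota\cong V\circ\varphi'|_{W_{E'}}.\tag{4}$$

*Descent to $F$.* By Lemmas 6.1 and 6.2, we may assume $\varphi_{\pi_1}|_{W_E}=\varphi_{\pi_E}$. Then $\varphi_{\pi_1}$ takes values in the normalizer $\mathcal N$ of $\Gamma_1$, whose order is prime to $ab$. In particular its inertia image is $\Gamma_1$. Applying the two lemmas modulo $a$, we may assume $\varphi_\pi|_{W_{F_1}}=\varphi_{\pi_1}$. So $\varphi_\pi$ also takes values in $\mathcal N$.

The image of $W_{F'}$ under $(\varphi_\pi\circ\iota,\varphi')$ therefore has order prime to $ab$. It equals the image of $W_{E'}$, because $E'/F'$ is a tower of cyclic extensions of degrees $a$ and $b$. Hence (4) gives
$$V\circ\varphi_\pi\circ\iota\cong V\circ\varphi'$$
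on all of $W_{F'}$. Also $\varphi_\pi$ is trivial on $I_F^{1/2+}=I_E^{(b/2)+}$. This proves part 2 of Theorem A.

Part 1 follows from (1) and Theorem 5.1. The parameter $\varphi_\pi$ also has property $(*)$. So Lemmas 5.3 and 5.4, applied to the whole $G_{\rm ad}(F)$-orbit of $\pi$, prove part 3.

For part 4, take $\psi$ of conductor $O$. The measure of [HII] gives $G(O)$ the volume $q^{-\dim G}|G(k)|$. Hence
$$\deg\pi=\mathrm{vol}(J)^{-1}=q^{(\dim G+r)/2}/|Z(k)|.$$
By part 1, the adjoint $L$-factor is $1$ and the adjoint Artin conductor is $\dim G+r$. So $|\gamma(0,\mathrm{Ad}\circ\varphi_\pi,\psi)|=q^{(\dim G+r)/2}$. Since $|S|=|Z(k)|$, the formula follows. ∎
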